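# The Hodge–Tate level: a sharp criterion for decomposing the de Rham complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ishizuka and Yoshikawa proved that the logarithmic de Rham complex of a smooth variety in characteristic $p$ decomposes if and only if its unit map splits. We show that in dimension $d$ it suffices to split the unit on the truncation in degrees $\le q$, where $q$ is the largest power of $p$ less than $d$. This is optimal for all $p$ and $d$: for every $r$ we construct a smooth projective variety of dimension $p^r+1$ whose first obstruction lies exactly in degree $p^r$. We also construct, for every $p$, a smooth Fano scheme over $\mathbb Z$ whose reduction modulo $p$ violates Kodaira vanishing.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p>0$. Let $X$ be a smooth $k$-variety of dimension $d$, and $D$ a simple normal crossings divisor, possibly zero. With $F$ the absolute Frobenius, put
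$$\Omega^i=\Omega^i_X(\log D),\qquad K=K_{X,D}=F_*\Omega_X^\bullet(\log D).$$
We omit $D$ when it is zero. The Cartier isomorphism identifies $\mathcal H^i(K)$ with $\Omega^i$, compatibly with products. A complex *decomposes* if it is isomorphic in the derived category to the sum of its shifted cohomology sheaves.

Let $M$ be a complex with $\mathcal H^{<0}(M)=0$ and $\mathcal H^0(M)\cong\mathcal O$. Call $M$ **$m$-split** if $\mathcal O\to\tau_{\le m}M$ has a retraction in the derived category. Define the **Hodge–Tate level**
$$\ell(X,D)=\inf\{m: K_{X,D}\text{ is not }m\text{-split}\}\in\{1,2,\dots,\infty\}.$$
Thus $\ell=\infty$ means that $(X,D)$ is log Hodge–Tate split in the sense of [IY].

### Previous results

- Deligne and Illusie [DI] proved that $X$ lifts to $W_2(k)$ if and only if $\tau_{\le1}K_X$ decomposes, and that $\tau_{\le p-1}K_X$ then decomposes. Kato [Ka] treated the logarithmic case.
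- For liftable $X$, every truncation in $p$ consecutive degrees decomposes. This is due to Drinfeld, Bhatt–Lurie and Li–Mondal [Dr, BL, LM], improving on Achinger–Suh [AS].
- Petrov [P1] computed the obstruction in degree $p$. He found a $(p+1)$-fold that lifts to $W(k)$ and has $\ell=p$. He also proved that $K_X$ decomposes if $X$ is quasi-$F$-split [P2].
- The main theorem of Ishizuka–Yoshikawa [IY, Theorem A] says that $K$ decomposes if and only if $\ell=\infty$. They also show that it suffices to decompose $\tau_{\le d-1}K$.

These results leave open whether there is any new obstruction beyond degree $p$. To my knowledge, the only finite levels previously known to occur are $1$ and $p$. Cheng [C] constructs nonzero differentials on every page of the Hodge-to-de Rham spectral sequence, but such differentials give no lower bound on the level.

### New results

**Theorem A.** Let $\ell=\ell(X,D)$.

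1. The complex $\tau_{[a,b]}K$ decomposes whenever $b-a<\ell$.
2. Either $\ell=\infty$, or $\ell=p^r<d$ for some $r\ge0$.
3. Let $d\ge2$, and let $q$ be the largest of $1,p,p^2,\dots$ that is less than $d$. Then $K$ decomposes if and only if $\mathcal O_X\to\tau_{\le q}K$ has a retraction.
4. In the conjugate spectral sequence $E_2^{ij}=H^i(X,\Omega^j)\Rightarrow H^{i+j}(X,K)$, we have $d_s=0$ for $2\le s\le\ell$. If $X$ is projective and $L$ is ample, then
$$\dim H^m(X,K)=\sum_{i+j=m}h^i(\Omega^j)\quad(m<\ell),$$
$$H^i(X,\Omega^j\otimes L^{-1})=0\quad(i+j<\min(\ell,d)).$$

The case $\ell=\infty$ is [IY, Theorem A]. Parts (1) and (2) also recover the decomposition in $p$ consecutive degrees for liftable varieties. By (3), Petrov's class is the only obstruction for a liftable variety of dimension at most $p^2$.

Our principal result is that every value allowed by (2) occurs.

**Theorem B.** Let $k$ be algebraically closed, $r\ge0$ and $n=p^r$. For every $d>n$ there is a smooth projective variety $X$ of dimension $d$ with the following properties.

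1. $\ell(X)=n$.
2. The conjugate differential $d_{n+1}\colon H^0(X,\Omega_X^n)\to H^{n+1}(X,\mathcal O_X)$ is nonzero. Hence $\dim H^m_{\rm dR}(X)=\sum_{i+j=m}h^i(\Omega_X^j)$ holds for $m<n$ and fails for $m=n$.
3. $X$ lifts to $W_2(k)$ if $r\ge1$, and to a smooth projective $W(k)$-scheme if $r$ is odd.

For each $r$ there is also a variety with properties (1)–(3) that has trivial canonical bundle and is a free quotient of a product of elliptic curves by a finite $p$-group.

So the levels of smooth projective $d$-folds are **exactly** $\infty$ and the powers of $p$ less than $d$. The number $q$ in Theorem A(3) cannot be lowered for any $p$ and $d$. Even for varieties that lift to $W(k)$, no fixed truncation detects decomposability.

Finally, the vanishing theorem of [IY] becomes false if Hodge–Tate splitting is replaced by liftability, even for Fano varieties.

**Theorem C.** For every prime $p$ there is a smooth projective Fano scheme $V$ over $\mathbb Z$, of relative dimension $p^2+2p$, with a very ample line bundle $L$ such that
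$$H^1(V_{\mathbb F_p},\,\omega\otimes L)\ne0.$$

In particular $V_k$ is not Hodge–Tate split. By [IY, Theorem C], the smooth Fano scheme $V_{W(k)}$ is therefore not globally $+$-regular.

Counterexamples to Kodaira vanishing go back to Raynaud [R], and Fano counterexamples are known [LR, T]. I know of no earlier one that lifts to $W_2(k)$. An unpublished counterexample in mixed characteristic has been attributed to Totaro; I have not been able to compare it with this one.

### Two elementary facts

We use the following throughout.

**(S1)** If $M\to M'$ is an isomorphism on $\mathcal H^0$ and $M'$ is $m$-split, then $M$ is $m$-split.

**(S2)** If $M$ is $m$-split, then $H^{m+1}(X,\mathcal O)\to H^{m+1}(X,M)$ is injective. Indeed, $H^{m+1}(X,\tau_{\le m}M)\to H^{m+1}(X,M)$ is always injective, because $H^m(X,\tau_{>m}M)=0$.

## 2. Proof of Theorem A

The next lemma replaces the use of de Rham stacks in [IY]. It is inspired by the description of $K$ through derived intersections [ACH, H], and by the observation of Bhatt and Vologodsky that $F^*K$ decomposes (see [P2]).

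**Lemma 2.1.** For each $i$ there is a morphism $\delta_i\colon K\to K\otimes\Omega^i[-i]$ in the derived category that is an isomorphism on $\mathcal H^i$.

*Proof.* Let $\mathcal O'=\mathcal O_X^p\subset\mathcal O_X$. Using the isomorphism $f\mapsto f^p$ from $\mathcal O_X$ to $\mathcal O'$, regard $K$ as the de Rham complex with its natural $\mathcal O'$-module structure. Let $T=(\Omega^1)^\vee$. Write $T'$ and $\Omega'^i$ for the $\mathcal O'$-modules obtained from $T$ and $\Omega^i$ by transport of structure.

Let $\mathcal D$ be the enveloping algebra of the Lie algebroid $T$, that is, the sheaf of crystalline logarithmic differential operators. The map $\xi\mapsto\xi^p-\xi^{[p]}$ is $p$-linear and has central values. For $D=0$ see [BMR]; the general case follows by restriction to $X\setminus D$. Thus $\mathcal D$ is an algebra over $\mathcal Z=\operatorname{Sym}_{\mathcal O'}T'$, and $T'$ acts by zero on the $\mathcal D$-module $\mathcal O_X$.

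Choose local coordinates with $D=\{x_1\cdots x_e=0\}$, and put
$$
\begin{array}{llll}
\partial_j=x_j\,\partial/\partial x_j,& q_j=\partial_j^{p-1}-1,&\gamma_j=dx_j/x_j&(j\le e),\\
\partial_j=\partial/\partial x_j,& q_j=\partial_j^{p-1},&\gamma_j=x_j^{p-1}dx_j&(j>e).
\end{array}
$$
The elements $z_j=q_j\partial_j$ form a basis of $T'$. The algebra $\mathcal D$ is free over $\mathcal Z$ on the monomials $x^\alpha\partial^\beta$ with $0\le\alpha_j,\beta_j<p$.

Let $\mathrm{Sp}=\mathcal D\otimes_{\mathcal O_X}\Lambda^\bullet T$ be the Spencer resolution of $\mathcal O_X$. Locally it is the Koszul complex for right multiplication by the $\partial_j$, and
$$K=\mathcal Hom_{\mathcal D}(\mathrm{Sp},\mathcal O_X)=R\mathcal Hom_{\mathcal D}(\mathcal O_X,\mathcal O_X).$$
Let $\mathrm{Ko}=\mathcal Z\otimes\Lambda^\bullet T'$ be the Koszul resolution of $\mathcal O'$ over $\mathcal Z$. Both resolutions are $\mathcal Z$-flat, so we have quasi-isomorphisms of complexes of $\mathcal D$-modules
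$$\overline{\mathrm{Sp}}:=\mathcal O'\otimes_{\mathcal Z}\mathrm{Sp}\ \longleftarrow\ \mathrm{Ko}\otimes_{\mathcal Z}\mathrm{Sp}\ \longrightarrow\ \bigoplus_i\Lambda^iT'\otimes_{\mathcal O'}\mathcal O_X[i].\tag{2.1}$$
Define $\delta_i$ as the $i$-th component of
$$K=\mathcal Hom_{\mathcal D}(\overline{\mathrm{Sp}},\mathcal O_X)\to R\mathcal Hom_{\mathcal D}(\overline{\mathrm{Sp}},\mathcal O_X)\cong\bigoplus_iK\otimes\Omega'^i[-i].$$
On $\mathcal H^i$, it sends a cocycle $\overline{\mathrm{Sp}}\to\mathcal O_X[i]$ to the induced map on $i$-th homology, $\Lambda^iT'\otimes\mathcal O_X\to\mathcal O_X$.

Locally, the middle term of (2.1) has exterior generators $\zeta_j,e_j$ with differentials $z_j,\partial_j$. For $|J|=i$, the element $\prod_{j\in J}(\zeta_j-q_je_j)$ is a cycle. It maps to $\zeta_J\otimes1$ on the right and to $(-1)^iq_Je_J$ on the left, where a subscript $J$ denotes the product over $J$.

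The forms $\gamma_I$ with $|I|=i$ give a basis of $\mathcal H^i(K)$. Since $(p-1)!=-1$, the value of $\gamma_I$ on $(-1)^iq_Je_J$ is $1$ if $I=J$ and $0$ otherwise. Hence $\mathcal H^i(\delta_i)$ is an isomorphism. ∎

*Proof of Theorem A.* (1) For $a\le i\le b$, choose a retraction $\tau_{\le b-i}K\to\mathcal O_X$. It exists because $b-i<\ell$. The composite
$$\tau_{\le b}K\xrightarrow{\ \delta_i\ }(\tau_{\le b-i}K)\otimes\Omega^i[-i]\longrightarrow\Omega^i[-i]$$
factors through $\tau_{[a,b]}K$ and is an isomorphism on $\mathcal H^i$. Together these maps give a decomposition.

(2) Suppose $n=\ell$ is finite. The obstruction to extending a retraction from $\tau_{\le n-1}K$ to $\tau_{\le n}K$ lies in $H^{n+1}(X,(\Omega^n)^\vee)$. This group must be nonzero, so $n<d$.

The remaining step is a variant of the multiplicative argument of [DI], and I claim no novelty for it; compare also the remarks on higher extensions in [P1]. If $n$ is not a power of $p$, choose $0<a<n$ with $p\nmid\binom na$. By (1), for each $i<n$ there is a map $\sigma_i\colon\Omega^i[-i]\to K$ inducing the identity on $\mathcal H^i$. Consider
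$$\Omega^n[-n]\to\Omega^a[-a]\otimes\Omega^{n-a}[a-n]\xrightarrow{\sigma_a\otimes\sigma_{n-a}}K\otimes K\to K,$$
where the first map is the comultiplication of the exterior algebra. It induces multiplication by $\binom na$ on $\mathcal H^n$. Together with the $\sigma_i$ it decomposes $\tau_{\le n}K$. So $K$ is $n$-split, a contradiction.

(3) If $K$ is $q$-split, then $\ell=\infty$ by (2), and $K$ decomposes by (1). The converse is clear.

(4) The differential $d_s$ leaving row $j$ is determined by $\tau_{[j-s+1,j]}K$, so it vanishes for $s\le\ell$. For $m<\ell$ and any line bundle $L$, part (1) gives
$$H^m(X,K\otimes L^{-1})\cong\bigoplus_{i+j=m}H^i(X,\Omega^j\otimes L^{-1}).$$
Taking $L=\mathcal O_X$ gives the dimension formula.

For the vanishing we argue as in [DI]. The terms of $K\otimes L^{-1}$ are $F_*(\Omega^j\otimes L^{-p})$. Hence vanishing in total degree $m$ for $L^p$ implies it for $L$. If $L$ is ample and $m<d$, it holds for all large powers of $L$, by Serre duality and Serre vanishing. ∎

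## 3. A model complex

Sections 3–6 prove Theorem B. As in [P1], the obstruction comes from a supersingular elliptic curve. We will express a relative de Rham complex explicitly in terms of the Poincaré bundle. Each Frobenius pullback then multiplies the degree of its first obstruction by $p$.

Let $G$ be a nontrivial finite abelian $p$-group, and put $\nu=|G|-1$. Every character of $G$ over a field of characteristic $p$ is trivial. For a $G$-scheme $U$, let $\mathsf D_G(U)$ be the bounded derived category of equivariant quasi-coherent sheaves.

Let $\epsilon\in\mathbb F_p[G]^\vee$ be the augmentation. Define
$$C^i=\Lambda^{i+1}\mathbb F_p[G]^\vee\quad(-1\le i\le\nu),\qquad\partial=\epsilon\wedge(-),\qquad Z^i=\ker(\partial|_{C^i}).$$
This complex is exact, and $Z^0=\mathbb F_p$. For $n\ge 1$ we have an exact sequence
$$0\to\mathbb F_p\to C^0\to\dots\to C^{n-1}\to Z^n\to0.\tag{3.1}$$
Its iterated connecting map sends each $c\in(Z^n)^G$ to a class $[c]\in H^n(G,\mathbb F_p)$.

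**Lemma 3.1.** Let $n=p^r$ and $G=(\mathbb Z/p^{r+3})^n$. Let $\chi_1,\dots,\chi_n\in H^1(G,\mathbb F_p)$ be the coordinates modulo $p$. There is $c\in(Z^n)^G$ with $[c]=\chi_1\cdots\chi_n$.

*Proof.* The modules $C_i=\Lambda^{i+1}\mathbb F_p[G]$, $i\ge0$, form a resolution of $\mathbb F_p$. Each $C_i$ is a direct sum of modules $\mathbb F_p[G/H]$, where $H$ is the stabilizer of an $(i+1)$-element subset of $G$. Here we use that the sign character of $H$ is trivial in $\mathbb F_p$.

The group $H$ acts freely on that subset. For $i\le n+1$ we get $|H|\le n+2\le p^{r+2}$, and hence $H\subset pG$.

Let $P_\bullet\to\mathbb F_p$ be a free resolution over $\mathbb F_p[G/pG]$. For $i\le n+1$, the functor $\operatorname{Hom}_G(C_i,-)$ is exact on $G/pG$-modules. So the identity of $\mathbb F_p$ lifts to an equivariant chain map $C_\bullet\to P_\bullet$ in degrees $\le n+1$.

The class $\chi_1\cdots\chi_n$ is inflated from $G/pG$, so it is represented by an invariant cocycle on $P_n$. Up to sign, the pullback of this cocycle to $C_n$ is the required $c$. ∎

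Let $E$ be an elliptic curve over $\mathbb F_p$, with trivial $G$-action. For an $\mathbb F_p$-algebra $R$, write $E_R=E\times\operatorname{Spec}R$. We regard quasi-coherent sheaves on $E_R$ as $\mathcal O_E\otimes R$-modules on $E$, and similarly for other varieties.

Let $\mathcal N$ be a line bundle on $E_{\mathbb F_p[[t]]}$, trivialized modulo $t$. Define
$$M(\mathcal N)=(\mathcal N\otimes_{\mathbb F_p}C^\bullet,\ t\otimes\partial)\in\mathsf D_G(E).$$
Its cohomology sheaves are $\mathcal O_E\otimes Z^i$.

Say that $\mathcal N$ has **order $n$ and leading class $h$** if its transition functions can be chosen congruent to $1+h_{\alpha\beta}t^n$ modulo $t^{n+1}$, where $h=[h_{\alpha\beta}]\in H^1(E,\mathcal O_E)$ is nonzero.

**Lemma 3.2.** Suppose $\mathcal N$ has order $n$ and leading class $h$. Then the following hold in $\mathsf D_G(E)$.

1. $M(\mathcal N)$ is $(n-1)$-split.
2. For every $c\in(Z^n)^G$, the composite $\mathcal O_E[-n-1]\xrightarrow{h\cup[c]}\mathcal O_E\to M(\mathcal N)$ is zero.

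*Proof.* The subcomplex with terms $t^{i+1}\mathcal N\otimes C^i$ is isomorphic to $(\mathcal N\otimes C^\bullet,1\otimes\partial)$, so it is acyclic. Dividing by it and truncating, we represent $\tau_{\le n}M(\mathcal N)$ by
$$\mathcal N/t\otimes C^0\to\mathcal N/t^2\otimes C^1\to\dots\to\mathcal N/t^n\otimes C^{n-1}\to\mathcal N/t^{n+1}\otimes Z^n,$$
with differential $t\otimes\partial$.

By hypothesis $\mathcal N/t^n=\mathcal O[t]/t^n$. As an $\mathcal O$-module,
$$\mathcal N/t^{n+1}=\mathcal V\oplus\bigoplus_{0<j<n}\mathcal Ot^j,$$
where $0\to\mathcal Ot^n\to\mathcal V\to\mathcal O\to0$ is an extension with class $\pm h$.

Group the summands $\mathcal Ot^j\otimes C^i$ according to $w=i-j$. The complex becomes the direct sum of the complexes
$$[\mathcal O\otimes C^w\to\mathcal Ot\otimes C^{w+1}\to\dots\to\mathcal Ot^{n-w}\otimes Z^n]\simeq\mathcal O\otimes Z^w[-w]\qquad(0<w<n)$$
and the complex
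$$M'=[\mathcal O\otimes C^0\to\dots\to\mathcal Ot^{n-1}\otimes C^{n-1}\to\mathcal V\otimes Z^n].$$
The only cohomology sheaves of $M'$ are $\mathcal O$ in degree $0$ and $\mathcal O\otimes Z^n$ in degree $n$. This proves (1).

The complex $M'$ is obtained by splicing (3.1) with the extension $\mathcal V\otimes Z^n$. So its connecting morphism $\mathcal O\otimes Z^n\to\mathcal O[n+1]$ sends $c$ to $\pm h\cup[c]$. Consecutive maps in a distinguished triangle compose to zero, which proves (2). ∎

## 4. The sum map on a power of a supersingular curve

Fix a supersingular elliptic curve $E/\mathbb F_p$ with Frobenius trace zero, so that $F^2=[-p]$. Such a curve exists for every $p$, by Deuring's theorem. For $j\ge0$ put
$$A_j=\Big\{((x_g),y)\in E^G\times E:\ \sum_gx_g=F^jy\Big\},\qquad\pi_j\colon A_j\to E,\quad(x,y)\mapsto y.$$
The group $G$ permutes the $x_g$. Eliminating the coordinate $x_0$ indexed by $0\in G$ gives a non-equivariant isomorphism $A_j\cong E^\nu\times E$ over $E$.

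The Frobenius twist of $A_j$ over $E$ is $A_{j+1}$. So the relative de Rham complex $K_{A_j/E}=F_{A_j/E*}\Omega^\bullet_{A_j/E}$ is an object of $\mathsf D_G(A_{j+1})$.

Let $S=\widehat{\mathcal O}_{E,0}$, with maximal ideal $\mathfrak m$ and tautological point $s\in E(S)$. Let $\mathcal P=\mathcal O([s]-[0])$ be the Poincaré bundle on $E_S$, rigidified along the zero section.

The Atiyah class of $\mathcal P$ in $H^1(E_S,\Omega^1_{E_S/S})\cong S$ is its degree, which is zero. So $\mathcal P$ has a connection $\nabla$ relative to $S$. After adding a constant form, we may assume that $\nabla$ is trivial modulo $\mathfrak m$. Compare [OV, §4] for such families of connections.

Let $\vartheta$ be a nonzero invariant vector field on $E$. Supersingularity gives $\vartheta^p=0$. Hence $\nabla_\vartheta^p$ is the $p$-curvature, and it is multiplication by an element $t\in\mathfrak m$.

**Lemma 4.1.**

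1. The element $t$ is a uniformizer, so $S=\mathbb F_p[[t]]$.
2. The bundle $\mathcal P_j=(F^j\times1)^*\mathcal P$ has order $p^j$.
3. On $(A_0)_S=(E^G)_S$ there is a horizontal, $G$-equivariant isomorphism $\pi_0^*\mathcal P\cong\bigotimes_g\mathrm{pr}_g^*\mathcal P$.

*Proof.* (1) Modulo $\mathfrak m^2$, the Poincaré bundle is a nontrivial deformation of $\mathcal O_E$. Suppose $t\in\mathfrak m^2$. By Cartier descent [Kz, Theorem 5.1], this deformation is then the Frobenius pullback of another deformation of $\mathcal O_E$. This is impossible, since $F^*=0$ on $H^1(E,\mathcal O_E)$.

(2) The bundle $\mathcal P$ has order $1$. Pulling it back by $F^j\times1$ is the same as pulling it back along the dual isogeny $(-F)^j$ on $\operatorname{Spec}S$. The latter sends $t$ to a unit times $t^{p^j}$.

(3) The theorem of the square gives an isomorphism of rigidified bundles. It is unique, and hence equivariant. The difference of the two connections is a global relative one-form, so it is translation invariant. It vanishes on each coordinate axis, so it is zero. ∎

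**Proposition 4.2.** For every $j\ge0$ there are isomorphisms
$$R\pi_{j*}\mathcal O_{A_j}\cong M(\mathcal P_j)\ \text{ in }\mathsf D_G(E),\qquad K_{A_j/E}\cong\pi_{j+1}^*M(\mathcal P_j)\ \text{ in }\mathsf D_G(A_{j+1}).$$

*Proof.* By flat base change along $F^j\colon E\to E$, we may assume $j=0$.

Let $R=\mathbb F_p[[t_g:g\in G]]$, with $G$ permuting the variables. The kernel $I$ of the map $R\to S$, $t_g\mapsto t$, is generated by the regular sequence $u_g=t_g-t_0$, $g\ne0$. Write $\mathcal P(t_g)$ for the base change of $\mathcal P$ along $t\mapsto t_g$. On $(A_0)_R$ consider
$$\mathcal M=\bigotimes_g\mathrm{pr}_g^*\mathcal P(t_g).$$
This is an equivariant line bundle with integrable connection relative to $R$. Form the equivariant complexes
$$N_1=R\pi_{0*}\mathcal M\ \text{ on }E_R,\qquad N_2=F_{A_0/E*}\big(\mathcal M\otimes\Omega^\bullet_{A_0/E}\big)\ \text{ on }(A_1)_R.$$

*Step 1. Locally, each $N_i$ is quasi-isomorphic to the Koszul complex on $(u_g)_{g\ne0}$, placed in degrees $0,\dots,\nu$.*

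Here we may forget $G$. Put $\mathcal N_g=\mathcal P(t_g)\otimes\mathcal P(t_0)^{-1}$. Under $A_0\cong E^\nu\times E$, Lemma 4.1(3) gives a horizontal isomorphism
$$\mathcal M\cong\big(\boxtimes_{g\ne0}\,\mathcal N_g\big)\boxtimes\mathcal P(t_0).$$
By the Künneth formula, it suffices to show that both $R\Gamma(E_R,\mathcal N_g)$ and $(F\times1)_*(\mathcal N_g\otimes\Omega_E^\bullet)$ are locally quasi-isomorphic to $[\mathcal O\xrightarrow{u_g}\mathcal O]$.

For the first complex, write $\mathcal N_g\cong\mathcal O([s']-[0])$ with $s'=s(t_g)-s(t_0)\in E(R)$. Consider
$$0\to\mathcal O([s']-[0])\to\mathcal O([s'])\to\mathcal O([s'])|_0\to0.$$
Since $R\Gamma(\mathcal O([s']))=R\cdot1$, we get $R\Gamma(\mathcal N_g)\simeq[R\xrightarrow{v}R]$, where $v$ generates the ideal of the locus $s'=0$. That ideal is $(u_g)$.

The second complex is $[\mathcal W\xrightarrow{\theta}\mathcal W]$, where $\mathcal W=(F\times1)_*\mathcal N_g$ is locally free of rank $p$ and $\theta=\nabla_\vartheta$. Additivity of $p$-curvature gives $\theta^p=u_g$.

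Every closed point $x$ of $E_R$ lies in the closed fibre, where the connection is trivial. By the Cartier isomorphism, $\operatorname{coker}\theta$ has a one-dimensional fibre at $x$. By Nakayama's lemma, $\mathcal W_x$ is a cyclic module over the local ring $\mathcal O_x[\theta]/(\theta^p-u_g)$. Comparing ranks shows that it is free of rank one. In the basis $1,\theta,\dots,\theta^{p-1}$, the complex is the sum of $[\mathcal O_x\xrightarrow{u_g}\mathcal O_x]$ and an acyclic complex. This completes Step 1.

*Step 2. Equivariantly, $N_1\cong\mathcal P[-\nu]$ and $N_2\cong\pi_1^*\mathcal P[-\nu]$, with $R$ acting through $S$.*

By Step 1, the cohomology of $N_i$ is concentrated in degree $\nu$ and is killed by $I$. So the canonical equivariant map
$$N_i\to\mathcal H^\nu(N_i\otimes_R^LS)[-\nu]$$
is an isomorphism. Lemma 4.1(3) and the projection formula give
$$N_1\otimes_R^LS\cong\mathcal P\otimes R\pi_{0*}\mathcal O,\qquad N_2\otimes_R^LS\cong\pi_1^*\mathcal P\otimes K_{A_0/E}.$$
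The line bundles $R^\nu\pi_{0*}\mathcal O$ and $\mathcal H^\nu(K_{A_0/E})\cong\omega_{A_1/E}$ are trivial. They are equivariantly trivial, because $G$ acts on a generating section through a character. This completes Step 2.

*Step 3. Specialization to the closed point.*

Apply $-\otimes_R^L\mathbb F_p$. Since $\mathcal M$ is $R$-flat and specializes to $(\mathcal O,d)$, the complexes $N_1$ and $N_2$ become $R\pi_{0*}\mathcal O$ and $K_{A_0/E}$.

On the other side, use the equivariant Koszul resolution $R\otimes\Lambda^\bullet\mathbb F_p[G]$ of $\mathbb F_p$, in which $g\mapsto t_g$. It gives
$$\mathcal P\otimes_R^L\mathbb F_p=(\mathcal P\otimes\Lambda^\bullet\mathbb F_p[G],\ t\otimes\iota_\epsilon),$$
where $\iota_\epsilon$ is contraction with $\epsilon$. The determinant of $\mathbb F_p[G]$ is the trivial representation. Hence $\Lambda^i\mathbb F_p[G]\cong C^{\nu-i}$ equivariantly, and $\iota_\epsilon$ corresponds to $\pm\partial$. Therefore $\mathcal P\otimes_R^L\mathbb F_p[-\nu]\cong M(\mathcal P)$. ∎

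**Corollary 4.3.** In $\mathsf D_G(A_{r+1})$ we have $K_{A_{r+1}}\cong\pi_{r+1}^*\big(M(\mathcal P_r)\otimes K_E\big)$.

*Proof.* Locally write $A_r\to E$ as $\operatorname{Spec}U\to\operatorname{Spec}O$. Then $A_{r+1}$ has coordinate ring $U\otimes_{O,F}O$. Its de Rham complex is $\Omega^\bullet_{U/O}\otimes_OF_*\Omega_O^\bullet$, with $d(a\otimes b)=da\otimes b+a\otimes db$.

The identity $(a\otimes b)^p=a^pb\otimes1$ shows that the module structure given by the absolute Frobenius agrees with the one given by the relative Frobenius on the first factor. Thus, canonically,
$$K_{A_{r+1}}=K_{A_r/E}\otimes\pi_{r+1}^*K_E.$$
Now apply Proposition 4.2. ∎

## 5. Hypersurface sections

To reach the optimal dimension we need to cut by hypersurfaces without lowering the level.

**Proposition 5.1.** Let $Y$ be a smooth projective $k$-variety and $H$ an ample line bundle. For $b\gg0$, every smooth divisor $X\in|H^{pb}|$ satisfies $\ell(X)\ge\ell(Y)$.

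*Proof.* Take $b$ so large that $H^i(Y,\Lambda^jT_Y(cX))=0$ for all $i>0$, $j\ge0$ and $c\ge1$. Suppose $K_Y$ is $m$-split.

*Step 1. The complex $K_{Y,X}$ is $m$-split.*

Since $\mathcal O(X)$ is a $p$-th power, $X$ has local equations $f_\alpha$ whose ratios are $p$-th powers of units. The forms $d\log f_\alpha$ therefore glue to a closed logarithmic form $\lambda$, which is fixed by the Cartier operator. Define a map of complexes
$$\Phi\colon K_Y\oplus K_Y[-1]\to K_{Y,X},\qquad(\alpha,\beta)\mapsto\alpha+\lambda\wedge\beta.$$
On $\mathcal H^j$ it induces the surjection in the exact sequence
$$0\to\Omega_Y^{j-1}(\log X)(-X)\to\Omega_Y^j\oplus\Omega_Y^{j-1}\to\Omega_Y^j(\log X)\to0.$$
Exactness is clear away from $X$. Along $X$, it is checked by taking $f_\alpha$ as a coordinate.

Put $V_j=\Omega_Y^j(\log X)^\vee$. The dual sequence is
$$0\to V_j\to\Lambda^jT_Y\oplus\Lambda^{j-1}T_Y\to V_{j-1}(X)\to0.$$
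By induction on $j$, starting from $V_0=\mathcal O_Y$, it gives
$$H^i(Y,V_j(cX))=0\qquad(i>j,\ c\ge1).\tag{5.1}$$

Let $N$ be the fibre of $\tau_{\le m}\Phi$. Its cohomology sheaves are $\Omega_Y^{j-1}(\log X)(-X)$, in degrees $1\le j\le m$. By (5.1),
$$\operatorname{Hom}(\mathcal H^j(N)[-j],\mathcal O_Y)=H^j(Y,V_{j-1}(X))=0.$$
Hence $\operatorname{Hom}(N,\mathcal O_Y)=0$. So the retraction $\tau_{\le m}(K_Y\oplus K_Y[-1])\to\tau_{\le m}K_Y\to\mathcal O_Y$ factors through $\tau_{\le m}K_{Y,X}$.

*Step 2. The complex $K_X$ is $m$-split.*

The terms and cohomology sheaves of $K_{Y,X}$ are locally free. So its restriction
$$K_{Y,X}|_X=F_*\big(\Omega_Y^\bullet(\log X)\otimes\mathcal O_Y/\mathcal O_Y(-pX)\big)$$
is $m$-split on $X$.

This complex maps quasi-isomorphically onto $F_*(\Omega_Y^\bullet(\log X)|_X)$. Indeed, the kernel is filtered by the complexes $\Omega_Y^\bullet(\log X)(-cX)|_X$ with $0<c<p$. If $x$ is a local coordinate defining $X$, contraction with $x\,\partial/\partial x$ is a null-homotopy of multiplication by $c$ on the $c$-th complex. So these complexes are acyclic.

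Finally, $K_X$ is a subcomplex of $F_*(\Omega_Y^\bullet(\log X)|_X)$ with the same $\mathcal H^0$. Apply (S1). ∎

## 6. Proof of Theorem B

Let $n=p^r$ and $G=(\mathbb Z/p^{r+3})^n$. We construct smooth projective varieties $X$ with the following property:

**(∗)** $K_X$ is $(n-1)$-split, and $H^{n+1}(X,\mathcal O_X)\to H^{n+1}(X,K_X)$ is not injective.

By (S2), property (∗) implies $\ell(X)=n$. It also forces a nonzero conjugate differential $d_s$ with target $E_s^{n+1,0}$. Necessarily $s\le n+1$, and Theorem A(4) excludes $s\le n$. So (∗) implies parts (1) and (2) of Theorem B.

**The quotient variety.** Choose an ordinary elliptic curve $E_0$ over $k$ and a point of order $p^{r+3}$ on it. Let $E_1$ be the quotient of $E_0$ by the subgroup this point generates. Then $G$ acts freely on $E_0^n$ by translations, with quotient $B=E_1^n$. Put
$$Y=(A_{r+1}\times_{\mathbb F_p}E_0^n)/G,\qquad f\colon Y\to E\times_{\mathbb F_p}B.$$
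The action is free, so $Y$ is a smooth projective $k$-variety of dimension $|G|+n$. Its canonical bundle is trivial, because $G$ acts on the top forms of the covering abelian variety through a character.

Pull back $M(\mathcal P_j)$ to $E\times E_0^n$ and descend it to a complex $M_j$ on $E\times B$. Formation of $K$ commutes with étale pullback. Hence Proposition 4.2, Corollary 4.3 and the Künneth formula give
$$K_Y\cong f^*(M_r\otimes K_{E\times B}),\qquad Rf_*\mathcal O_Y\cong M_{r+1}.\tag{6.1}$$
These isomorphisms respect the unit maps up to nonzero scalars, since they are isomorphisms on $\mathcal H^0$. By Lemmas 3.2(1) and 4.1(2), the complex $M_j$ is $(p^j-1)$-split.

**$Y$ satisfies (∗).** Curves have level $\infty$ by Theorem A(2), so the unit of $K_{E\times B}$ has a retraction. By (6.1) we obtain a map $K_Y\to f^*M_r$ that is an isomorphism on $\mathcal H^0$. By (S1), $K_Y$ is $(n-1)$-split.

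Let $h$ be the leading class of $\mathcal P_r$. Let $\eta\in H^{n+1}(E\times B,\mathcal O)$ be the image of the equivariant class $h\cup\chi_1\cdots\chi_n$. Then $\eta$ is the external product
$$\eta=h\times\xi\times\dots\times\xi,$$
where $\xi\in H^1(E_1,\mathcal O)$ is the class of the connected $\mathbb Z/p$-subcover of $E_0\to E_1$. Since $k$ is algebraically closed, the Artin–Schreier sequence shows that $H^1_{\text{ét}}(E_1,\mathbb F_p)\to H^1(E_1,\mathcal O)$ is injective. So $\xi\ne0$, and $\eta\ne0$.

By Lemmas 3.1 and 3.2(2), $\eta$ maps to zero in $H^{n+1}(E\times B,M_r)$. By the first isomorphism in (6.1), $f^*\eta$ maps to zero in $H^{n+1}(Y,K_Y)$.

On the other hand, $M_{r+1}$ is $n$-split, because $p^{r+1}-1\ge n$. By (S2) and the second isomorphism in (6.1), the map
$$f^*\colon H^{n+1}(E\times B,\mathcal O)\to H^{n+1}(Y,\mathcal O_Y)$$
is injective. So $f^*\eta\ne0$, which proves (∗) for $Y$.

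**All dimensions $d>n$.** Suppose $Y'$ satisfies (∗) and $\dim Y'\ge n+2$. By Bertini's theorem, choose a smooth connected divisor $X\subset Y'$ as in Proposition 5.1, of degree so large that $H^{n+1}(Y',\mathcal O(-X))=0$.

Then $K_X$ is $(n-1)$-split, and $H^{n+1}(Y',\mathcal O)\to H^{n+1}(X,\mathcal O)$ is injective. By functoriality of the de Rham complex, $X$ satisfies (∗).

Starting from $Y$ and repeating, we reach dimension $n+1$. Taking a product with $\mathbb P^1$ preserves (∗), so we obtain every dimension $d>n$.

**Liftings.** If $r\ge1$, then $\tau_{\le1}K_X$ decomposes, so $X$ lifts to $W_2(k)$ by [DI, §3].

If $r$ is odd, then $F^{r+1}=[(-p)^{(r+1)/2}]$ on $E$. Lift $E$ to $\mathbb Z_p$. The equation
$$\sum_gx_g=(-p)^{(r+1)/2}\,y$$
defines an abelian scheme lifting $A_{r+1}$ together with its $G$-action. The curve $E_1$ lifts to $W(k)$, and its finite étale Galois cover $E_0$ lifts with it. So $Y$ has a smooth projective lifting to $W(k)$.

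At each cutting step, choose $H$ to be the restriction of an ample bundle on the lifting. For $b\gg0$ the equation of $X$ lifts, by Serre vanishing, and defines a smooth projective lifting of $X$. ∎

## 7. Proof of Theorem C

Lauritzen and Rao [LR] projectivize the Frobenius pullback of a homogeneous bundle. We use a divided power instead, which is defined over $\mathbb Z$.

Put $N=\binom{p+1}2+2$. Let $\mathrm{Gr}$ be the Grassmannian over $\mathbb Z$ of rank two quotients $\mathcal O^N\to Q$, and let $\mathcal O(1)=\det Q$. It has relative dimension $p(p+1)$ and canonical bundle $\mathcal O(-N)$.

The divided power $\mathcal E=\Gamma^pQ$ has rank $p+1$ and determinant $\mathcal O(N-2)$. Define
$$V=\operatorname{Proj}_{\mathrm{Gr}}\operatorname{Sym}\mathcal E.$$
This scheme is smooth and projective over $\mathbb Z$, of relative dimension $p^2+2p$. Write $\mathcal O(a,b)$ for the tensor product of $\mathcal O_V(a)$ with the pullback of $\mathcal O(b)$.

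The surjection $\Gamma^p(\mathcal O^N)\to\mathcal E$ embeds $V$ in $\mathbb P(\Gamma^p\mathbb Z^N)\times\mathrm{Gr}$. Hence $\mathcal O(a,b)$ is very ample for $a,b>0$. The canonical bundle formula gives
$$\omega_V^{-1}=\mathcal O(p+1,2),$$
so $V$ is Fano. Take $L=\mathcal O(p+2,1)$. Then $\omega_V\otimes L=\mathcal O(1,-1)$, and therefore
$$H^1(V_{\mathbb F_p},\omega\otimes L)=H^1(\mathrm{Gr}_{\mathbb F_p},\mathcal E(-1)).$$
We show that this group is nonzero by comparing sections in the two characteristics.

*Characteristic zero.* Here $\mathcal E(-1)=\operatorname{Sym}^pQ\otimes(\det Q)^{-1}$ is the irreducible homogeneous bundle of weight $(p-1,-1,0,\dots,0)$. This weight is not dominant, so the bundle has no nonzero sections, by Borel–Weil. The group $H^0(\mathrm{Gr},\mathcal E(-1))$ over $\mathbb Z$ is torsion-free, so it is also zero.

*Characteristic $p$.* Let $u,v$ be the sections of $Q$ given by the first two basis vectors. Consider the rational section
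$$\sigma=\frac{u^{[p-1]}\,v}{u\wedge v}$$
of $\mathcal E(-1)$, where brackets denote divided powers.

On the open set where $u\ne0$, complete $u$ to a local basis $u,w$ and write $v=\alpha u+\beta w$. Since $u^{[p-1]}u=p\,u^{[p]}=0$, we get
$$\sigma=\frac{u^{[p-1]}\,w}{u\wedge w}.$$
So $\sigma$ is regular and nonzero on this open set. Its complement has codimension two. Hence $\sigma$ extends to a nonzero element of $H^0(\mathrm{Gr}_{\mathbb F_p},\mathcal E(-1))$.

*Conclusion.* Let $\mathsf H=H^1(\mathrm{Gr},\mathcal E(-1))$, a finitely generated abelian group. The long exact sequence for multiplication by $p$ gives injections
$$H^0(\mathrm{Gr}_{\mathbb F_p},\mathcal E(-1))\hookrightarrow\mathsf H[p],\qquad\mathsf H/p\mathsf H\hookrightarrow H^1(\mathrm{Gr}_{\mathbb F_p},\mathcal E(-1)).$$
The first shows that $\mathsf H$ has nonzero $p$-torsion, so $\mathsf H/p\mathsf H\ne0$. The second then proves the theorem. ∎
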